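\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\title{Sharp Lifespan and the Strauss Conjecture for Semilinear Wave
Equations with Variable Coefficients and Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet problem for
\[
u_{tt}-\partial_i(a_{ij}(x)\partial_ju)=|u|^p,\qquad (x,t)\in\Omega^c\times(0,\infty),\quad n\ge3,
\]
where $\Omega\subset\R^n$ is a smooth compact obstacle, $a_{ij}=\delta_{ij}$ for large $|x|$, and
the data are compactly supported and of size $\eps$. Let $p_1(n)$ be the positive root of
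$\gamma=2+(n+1)p-(n-1)p^2$.

For every obstacle, all coefficients and all nonzero data, of any sign, we prove that for small
$\eps$ the lifespan is at most $C\eps^{-2p(p-1)/\gamma}$ if $p<p_1(n)$, and at most
$\exp(C\eps^{-p(p-1)})$ if $p=p_1(n)$. If the obstacle is star-shaped and the coefficients satisfy
a Herglotz type condition, we prove that both bounds are sharp, and that global finite energy weak
solutions exist for $p_1(n)<p<\frac{n+3}{n-1}$. This establishes the Strauss conjecture for such
exterior domains in every dimension $n\ge3$. For $n=3,4$ the bounds are sharp outside every
nontrapping obstacle.
\end{abstract}

\section{Introduction}

We consider the initial-boundary value problem
\begin{equation}\label{P}
\left\{\begin{array}{ll}
u_{tt}-Lu=|u|^p, & (x,t)\in\Omega^c\times(0,\infty),\\
u(0,x)=\eps f(x),\quad u_t(0,x)=\eps g(x), & x\in\Omega^c,\\
u|_{\partial\Omega}=0, & t\ge0,
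\end{array}\right.
\end{equation}
where $n\ge3$ and $L=\partial_i(a_{ij}(x)\partial_j)$, with summation over repeated indices. The
obstacle $\Omega\subset B_R=\{|x|<R\}$ is compact with smooth boundary, and may be empty. Its
complement $\Omega^c$ is connected. The matrix $A=(a_{ij})$ is smooth, symmetric and positive
definite on $\overline{\Omega^c}$, and $A=I$ for $|x|\ge R$. The data satisfy
\begin{equation}\label{data}
(f,g)\in H^1_0(\Omega^c)\times L^2(\Omega^c),\qquad f=g=0\ \text{ for }|x|>R.
\end{equation}
We put $\gamma=2+(n+1)p-(n-1)p^2$ and denote its positive root, the Strauss exponent, by $p_1(n)$.
Throughout the paper $1<p<\frac{n+3}{n-1}$. This range contains $p_1(n)$.

For the Cauchy problem with $A=I$, Strauss conjectured that $p_1(n)$ separates blowup from small
data global existence. John \cite{John} had proved this for $n=3$, $p\ne p_1(3)$. In higher
dimensions, blowup is due to Sideris \cite{Sid} for $p<p_1(n)$, and to Yordanov and Zhang \cite{YZ}
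and Zhou \cite{Zhou} for $p=p_1(n)$. Global existence is due to Georgiev, Lindblad and Sogge
\cite{GLS}; see also Tataru \cite{Tat}. The lifespan has order $\eps^{-2p(p-1)/\gamma}$ for
$p<p_1(n)$; for $n\ge4$ the lower bound is due to Lai and Zhou \cite{LZ14}. For $p=p_1(n)$ and
$n\ge4$, Takamura and Wakasa \cite{TW} proved the upper bound $\exp(C\eps^{-p(p-1)})$. Lindblad and
Sogge \cite{LS} proved the matching lower bound when $n\le8$ or the solution is radial.

For problem \eqref{P}, Zhou and Han \cite[Theorem 1.1]{ZH} proved blowup, with the lifespan bound
$C\eps^{-2p(p-1)/\gamma}$, when $p<p_1(n)$, $f,g\ge0$ and $f\not\equiv0$. At $p=p_1(n)$, with
$A=I$, Lai and Zhou treated the exterior of a ball for $n=3$ \cite{LZ15}, and the dimensions
$n\ge5$ under a restriction on the support of the data \cite{LZ16}. Sobajima and Wakasa \cite{SW}
treated the exterior of a ball for all $n\ge3$, under an integral sign condition on $g$. Wakasa and
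Yordanov \cite{WY} treated variable coefficients without a boundary. For $n=2$ see \cite{LLWW}.

Less is known about existence. Outside nontrapping obstacles, global solutions exist for $p>p_1(n)$
when $n=3,4$ \cite{DMSZ,HMSSZ}. Sharp lower bounds for the lifespan are known for $n=3$,
$2\le p<p_1(3)$ \cite{Yu,Wang}, and for $n=4$, $p=2$ \cite{ZZ,Wang}. The tables in \cite{LLWW} list
no other sharp lower bound, and for $n\ge5$ they list global existence only for $p=2$. To our
knowledge, global existence for $p$ just above $p_1(n)$ was not known for any nonempty obstacle
when $n\ge5$.

A \emph{weak solution} on $[0,T)$ is a function $u$ with
$(u,u_t)\in L^\infty_{\rm loc}([0,T);H^1_0\times L^2)$ that is supported in $\{|x|\le t+R\}$,
solves the equation in the sense of distributions and takes the given data. We call it
\emph{admissible} if the energy
\[
\int_{\Omega^c}\Big(\frac12u_t^2+\frac12A\nabla u\cdot\nabla u-\frac{|u|^pu}{p+1}\Big)dx
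\]
is at most its initial value for almost every $t$. The \emph{lifespan} $T(\eps)$ is the supremum of
all $T$ for which an admissible solution exists on $[0,T)$. If $p\le\frac n{n-2}$, then
$|u|^p\in L^\infty_{\rm loc}L^2$, so weak solutions are unique and conserve energy, and $T(\eps)$ is
the usual lifespan. This covers $p\le p_1(n)$ when $n=3,4$.

Our first theorem extends that of \cite{ZH} to the critical exponent and removes the sign
condition.

\begin{theorem}\label{T1}
Let $1<p\le p_1(n)$, and let $(f,g)\ne(0,0)$ satisfy \eqref{data}. There are $\eps_0,C>0$ such that
for $0<\eps\le\eps_0$,
\begin{equation}\label{upper}
T(\eps)\le\begin{cases}C\eps^{-2p(p-1)/\gamma},&p<p_1(n),\\
\exp\big(C\eps^{-p(p-1)}\big),&p=p_1(n).\end{cases}
\end{equation}
If $f,g\ge0$, the same bounds hold for the existence time of every weak solution, admissible or not.
\end{theorem}

For the converse we assume one of the following conditions.
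\begin{itemize}
\item[(A)] $\Omega$ is star-shaped, that is, $x\cdot\mathbf n\ge0$ on $\partial\Omega$ for the outer
normal $\mathbf n$ of $\Omega$. Moreover $(x\cdot\nabla)A<2A$ on $\overline{\Omega^c}$ as quadratic
forms.
\item[(B)] $n\in\{3,4\}$, $p\le p_1(n)$, and finite energy functions $v$ with
$v|_{\partial\Omega}=0$ satisfy
\begin{equation}\label{S}
\|v\|_{L_t^{\frac{n+2}{n-2}}L_x^{\frac{2(n+2)}{n-2}}}
+\big\||\nabla_{t,x}v|+|v|\big\|_{L^2_tL^2_x(|x|\le R+1)}
\le C\big(\|\nabla_{t,x}v(t_1)\|_{L^2}+\|v_{tt}-Lv\|_{L^1_tL^2_x}\big)
\end{equation}
on every time interval $[t_1,t_2]$, with $C$ independent of the interval.
\end{itemize}
For $A=c(|x|)^2I$, the inequality in (A) is Herglotz's nontrapping condition $rc'(r)<c(r)$. Estimate
\eqref{S} holds when $A=I$ and $\Omega$ is any nontrapping obstacle. It combines the Strichartz
estimates of Blair, Smith and Sogge \cite{BSS} with the local energy decay and globalization
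results of \cite{SS,Burq,Met}.

\begin{theorem}\label{T2}
Assume {\rm(A)} or {\rm(B)}, and let $(f,g)$ satisfy \eqref{data}. There are $\eps_0,c>0$ such that
for $0<\eps\le\eps_0$,
\begin{equation}\label{lower}
T(\eps)\ge\begin{cases}c\,\eps^{-2p(p-1)/\gamma},&1<p<p_1(n),\\
\exp\big(c\,\eps^{-p(p-1)}\big),&p=p_1(n).\end{cases}
\end{equation}
If {\rm(A)} holds and $p_1(n)<p<\frac{n+3}{n-1}$, then \eqref{P} has a global admissible solution
for $0<\eps\le\eps_0$.
\end{theorem}

\begin{remark}
Under {\rm(A)}, the two theorems determine the critical exponent and the order of the lifespan for
all $n\ge3$ and all nonzero data. For $p=p_1(n)$ and $n\ge9$, the bound \eqref{lower} appears to be
new even when $\Omega=\emptyset$ and $A=I$.
\end{remark}

\begin{remark}
One would like Theorem \ref{T2} for every nontrapping geometry in every dimension. We do not prove
this for $n\ge5$. Conditions {\rm(A)} and {\rm(B)} enter only in Lemma \ref{LB}. We also do not
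prove uniqueness when $p>\frac n{n-2}$.
\end{remark}

Theorem \ref{T1} rests on the test function method of Ikeda, Sobajima and Wakasa \cite{ISW}, with
test functions of the type used in \cite{YZ,ZH,WY,SW}. The sign condition is removed by unique
continuation and a comparison of two test functions. Theorem \ref{T2} rests on Lemma \ref{Lblock},
a localized relative of the weighted Strichartz estimates of \cite{GLS,Tat} that has no logarithmic
loss. The wave scattered by the obstacle is controlled with the multipliers of Morawetz \cite{Mor}.
We apply them to the nonlinear equation itself, so $|u|^p$ never has to be differentiated.

Section 2 contains the test functions and the estimates for the free wave equation. Theorem
\ref{T1} is proved in Section 3 and Theorem \ref{T2} in Section 4.

\section{Preliminaries}

We write $r=|x|$, $\la r\ra=(1+r^2)^{1/2}$, $\partial=(\partial_t,\nabla)$ and $p'=p/(p-1)$.
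Functions on $\Omega^c$ are extended by zero to $\R^n$. Fix a smooth radial function
$0\le\chi\le1$ that vanishes near $\overline{B_R}$ and equals $1$ for $r\ge R+1$. We put
\[
q=\frac{2(n+1)}{n-1},\qquad \mu=\frac{(n-1)(p-1)}2-1\in(-1,1),\qquad
\delta=1-\frac{p+1}q=\frac{1-\mu}{n+1}>0,
\]
and note that
\begin{equation}\label{mu}
\frac1p-\mu=\frac\gamma{2p}.
\end{equation}

We begin with the test functions. Let $0\le\lambda\le1$, and let $\Delta H=\lambda^2H$ on $\R^n$.
By Hardy's inequality and the Lax--Milgram theorem, there is a unique $z\in\dot H^1_0(\Omega^c)$
with $\lambda z\in L^2$ and $(\lambda^2-L)z=[\Delta,\chi]H$. The function $\phi[H]=\chi H+z$ is
smooth on $\overline{\Omega^c}$ and satisfies
\[
L\phi=\lambda^2\phi,\qquad\phi|_{\partial\Omega}=0.
\]
Let $h(x)$ be the average of $e^{x\cdot\omega}$ over $\omega\in S^{n-1}$. Then $h\ge1$ and
$h\approx\la r\ra^{-(n-1)/2}e^r$. Define
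\[
\phi_\lambda=\phi[h(\lambda\,\cdot)],\qquad\psi_\lambda(t,x)=e^{-\lambda t}\phi_\lambda(x).
\]

\begin{lemma}\label{Ltest}
We have $0<\phi_0\le C$ in $\Omega^c$. Uniformly for $0\le\lambda\le1$, $t\ge0$ and $r\le t+R$,
\begin{equation}\label{psi}
c\,\phi_0\la\lambda t\ra^{-\frac{n-1}2}e^{-\lambda|t-r|}\le\psi_\lambda
\le C\phi_0\la\lambda t\ra^{-\frac{n-1}2}e^{-\lambda|t-r|/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\phi_\lambda=\chi h(\lambda\,\cdot)+z_\lambda$. The norms of $\nabla z_\lambda$ and
$\lambda z_\lambda$ in $L^2$ are uniformly bounded. By elliptic regularity and uniqueness,
$\lambda\mapsto z_\lambda$ is continuous from $[0,1]$ to $C^1$ of any compact subset of
$\overline{\Omega^c}$. Comparison with the supersolution $r^{2-n}$ gives $|z_\lambda|\le Cr^{2-n}$
for $r\ge R+1$. Hence $\phi_\lambda\approx h(\lambda x)$ outside a ball independent of $\lambda$.

The strong maximum principle and Hopf's lemma now give $\phi_\lambda>0$ in $\Omega^c$ and
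$\partial_{\mathbf n}\phi_\lambda>0$ on $\partial\Omega$. Since $[0,1]$ is compact,
$\phi_\lambda\approx\phi_0$ uniformly inside that ball. Thus
$\phi_\lambda\approx\phi_0h(\lambda x)$ in $\Omega^c$, and
$\psi_\lambda\approx\phi_0\la\lambda r\ra^{-(n-1)/2}e^{-\lambda|t-r|}$ for $r\le t+R$. In this
region $c\la\lambda r\ra\le\la\lambda t\ra\le C\la\lambda r\ra\la\lambda(t-r)\ra$, and \eqref{psi}
follows.
\end{proof}

\begin{lemma}\label{Lpair}
Let $(f,g)\ne(0,0)$ satisfy \eqref{data}. There are $\lambda\in(0,1]$ and a smooth solution of
$L\phi=\lambda^2\phi$ with $|\phi|\le C\phi_\lambda$ and $\int(g+\lambda f)\phi\,dx=1$.
\end{lemma}

\begin{proof}
For a real spherical harmonic $Y$ of degree $l$, let
$H=r^{1-n/2}I_{l+n/2-1}(\lambda r)Y(x/r)$. Then $\Delta H=\lambda^2H$ and $|H|\le Ch(\lambda x)$.
As in the last proof, $|\phi[H]|\le C\phi_\lambda$. Suppose that $\int(g+\lambda f)\phi[H]\,dx=0$
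for all $Y$ and all $\lambda\in(0,1]$.

Let $y_\lambda=(\lambda^2-L)^{-1}(g+\lambda f)\in H_0^1(\Omega^c)$. Since $\chi$ vanishes on the
support of the data, Green's formula gives
\[
0=\int(g+\lambda f)z\,dx=\int y_\lambda[\Delta,\chi]H\,dx
=\int_{r=R+1}(y_\lambda\partial_rH-H\partial_ry_\lambda)\,dS.
\]
For $r>R$, the $Y$-component of $y_\lambda$ is a multiple of $r^{1-n/2}K_{l+n/2-1}(\lambda r)$. The
modified Bessel functions $I_\nu,K_\nu$ have nonzero Wronskian, so this multiple is zero. Hence
$y_\lambda=0$ for $r>R$.

Let $\varrho_j^2>0$ and $\Pi_j$ be the distinct Dirichlet eigenvalues and the eigenprojections of
$-L$ on the connected domain $\Omega^c\cap B_{R+1}$. On this domain
\[
y_\lambda=\sum_j(\lambda^2+\varrho_j^2)^{-1}\Pi_j(g+\lambda f).
\]
The right side is meromorphic in $\lambda\in\mathbb C$. Its restriction to the shell $R<r<R+1$
vanishes for $\lambda\in(0,1]$, hence for all $\lambda$. Taking the residue at
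$\lambda=i\varrho_j$, we see that $\Pi_jg$ and $\Pi_jf$ vanish on the shell. By unique continuation
for second order elliptic equations they vanish identically. So $f=g=0$, a contradiction.
\end{proof}

We turn to the free wave equation on $\R^{1+n}$. Let $E$ be the forward fundamental solution of
$\Box=\partial_t^2-\Delta$. In the open cone $t>r$ it equals $c_n(t^2-r^2)^{-(n-1)/2}$, where
$c_n=0$ for odd $n$. We shall use the estimate of Strichartz \cite{Str},
\begin{equation}\label{disp}
\big\||D|^{-1}\sin(t|D|)\varphi\big\|_{L^q(\R^n)}\le Ct^{-2/q}\|\varphi\|_{L^{q'}(\R^n)}.
\end{equation}
The next lemma adapts his argument to a pair of null hyperplanes. In it $D_y=-i\nabla_y$ acts on
$y\in\R^{n-1}$, and $J_\nu$ is the Bessel function.

\begin{lemma}\label{Lnull}
For all $M_1,M_2>0$,
\[
\Big\|\int_{M_2}^{2M_2}J_0\big(\sqrt{\alpha\beta}\,|D_y|\big)\varphi(\beta,\cdot)\,d\beta
\Big\|_{L^q_{\alpha,y}([M_1,2M_1]\times\R^{n-1})}
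\le C(M_1M_2)^{-1/q}\|\varphi\|_{L^{q'}_{\beta,y}}.
\]
\end{lemma}

\begin{proof}
After rescaling $\alpha,\beta,y$ by $M_1,M_2,\sqrt{M_1M_2}$, we may assume $M_1=M_2=1$. Put
$d=n-1$ and $\rho=\sqrt{\alpha\beta}\in[1,2]$. Replace the multiplier $J_0(\rho|\xi|)$ by the
analytic family
\[
m_\nu=(2\rho/|\xi|)^\nu J_\nu(\rho|\xi|),\qquad -1\le\operatorname{Re}\nu\le d/2.
\]
All constants below have admissible growth in $\operatorname{Im}\nu$ for Stein's interpolation
theorem \cite{StW}.

For $\operatorname{Re}\nu=d/2$, the kernel of $m_\nu$ is
$\pi^{-d/2}(\rho^2-|y|^2)_+^{\nu-d/2}/\Gamma(\nu-d/2+1)$. It is bounded, so the operator maps $L^1$
to $L^\infty$.

For $\operatorname{Re}\nu=-1$, the multiplier is bounded for $|\xi|\le1$. For $|\xi|\ge1$,
\[
m_\nu=\sum_\pm c_\pm(\nu)\,\rho^{\nu-\frac12}|\xi|^{-\nu-\frac12}e^{\pm i\rho|\xi|}
+O(|\xi|^{-1/2}).
\]
The kernel $|\xi|^{1/2}e^{\pm i|\xi|\sqrt\alpha\sqrt\beta}$ defines an operator on $L^2(1,2)$ that
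is bounded uniformly in $\xi$, by Plancherel's theorem in the variables $\sqrt\alpha,\sqrt\beta$.
By Plancherel's theorem in $y$, our operator is bounded on $L^2$.

The value $\nu=0$ corresponds to the weight $d/(d+2)=2/q$ on the $L^2$ bound. Interpolation gives
the lemma.
\end{proof}

For dyadic numbers $1\le U\le T$, let
\[
\Gamma_{T,U}=\{(t,x):\ T\le t<2T,\ U\le t-r<2U\}.
\]
These blocks partition $\{t-r\ge1\}$, and $|\Gamma_{T,U}|\le CT^nU$.

\begin{lemma}\label{Lblock}
Let $F$ be supported in $\Gamma_{T',U'}$, and let $w=E*F$. Then $w=0$ on $\Gamma_{T,U}$ unless
$T'\le T$ and $U'\le U$. Moreover
\begin{equation}\label{block}
\|w\|_{L^q(\Gamma_{T,U})}\le C\Big(\frac{T'U'}{TU}\Big)^{1/q}
\Big(\frac{U'}U\,(T'U)^{\frac{n+1}2}\Big)^{\delta}\|F\|_{L^{q/p}}.
\end{equation}
If $U\ge8T'$, then also
\begin{equation}\label{tail}
|w|\le C(TU)^{-\frac{n-1}2}\|F\|_{L^1}\qquad\text{on }\Gamma_{T,U}.
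\end{equation}
\end{lemma}

\begin{proof}
The first claim is causality. If $U\ge8T'$, $(t,x)\in\Gamma_{T,U}$ and
$(t',x')\in\Gamma_{T',U'}$, then $t-t'-|x-x'|\ge U/2$ and $t-t'\ge T/2$. This gives \eqref{tail}.

To prove \eqref{block}, cut both blocks into finitely many sectors of angular diameter at most
$\pi/6$, and treat one pair of sectors at a time. After a rotation, $x_1\ge-r/2$ on both sectors.
By density we may take $F$ smooth. On the half space $\tau=t+x_1>0$, use the coordinates
\[
\alpha=\frac{t^2-r^2}\tau,\qquad\beta=-\frac1\tau,\qquad y=\frac{(x_2,\dots,x_n)}\tau .
\]
They map this half space onto $\{\beta<0\}$, and
\[
dt^2-|dx|^2=\tau^2(d\alpha\,d\beta-|dy|^2),\qquad
dt\,dx=\tfrac12\tau^{n+1}d\alpha\,d\beta\,dy .
\]
By conformal covariance, $\tilde w=\tau^{(n-1)/2}w$ is the forward solution of
$(4\partial_\alpha\partial_\beta-\Delta_y)\tilde w=\tilde F$, where $\tilde F=\tau^{(n+3)/2}F$.
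Taking the Fourier transform in $y$ and using the Riemann function, we obtain
\begin{equation}\label{riem}
\tilde w(\alpha,\beta)=\frac14\iint_{\alpha'<\alpha,\ \beta'<\beta}
J_0\big(\sqrt{(\alpha-\alpha')(\beta-\beta')}\,|D_y|\big)\tilde F(\alpha',\beta')\,d\alpha'd\beta'.
\end{equation}
On both sectors $t/2\le\tau\le2t$. The $L^q$ norms of $w$ and $\tilde w$ over corresponding sets
agree up to a constant factor, and
\begin{equation}\label{Ftilde}
\|\tilde F\|_{L^{q/p}}\le CT'^{(n+1)\delta}\|F\|_{L^{q/p}}.
\end{equation}
On the source sector and on the target sector we have, respectively,
\[
\frac{U'}2\le\alpha'\le8U',\quad\frac1{4T'}\le-\beta'\le\frac2{T'};\qquad\qquad
\frac U2\le\alpha\le8U,\quad\frac1{4T}\le-\beta\le\frac2T.
\]

Split \eqref{riem} into the pieces $\tilde w_{M_1,M_2}$ where $\alpha-\alpha'\in[M_1,2M_1)$ and
$\beta-\beta'\in[M_2,2M_2)$, with $M_1,M_2\in2^{\mathbb Z}$. Only $M_1\le8U$ and $M_2\le2/T'$ occur.
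If $U\ge32U'$, then $M_1\approx U$. If $T\ge16T'$, then $M_2\approx1/T'$. So in every case that
occurs,
\[
\min(M_1,U')\le C\ell_1,\quad\min(M_2,1/T)\le C\ell_2,\qquad\text{where }
\ell_1=\frac{M_1U'}U,\quad\ell_2=\frac{M_2T'}T .
\]

Fix $M_1,M_2$. Write $\tilde F=\sum_j\tilde F_j$ by restricting to a grid of boxes with sides $M_1$
in $\alpha'$, $M_2$ in $\beta'$ and $\sqrt{M_1M_2}$ in each $y$ variable. The kernel of
$J_0(\rho|D_y|)$ is supported in $|y|\le\rho$. Hence the corresponding parts $\tilde w_j$ of
$\tilde w_{M_1,M_2}$ are supported in fixed dilates of these boxes, and have bounded overlap. For
fixed $\beta$, Minkowski's inequality and Lemma \ref{Lnull} give
\[
\|\tilde w_j(\cdot,\beta,\cdot)\|_{L^q_{\alpha,y}}
\le C(M_1M_2)^{-1/q}\int\|\tilde F_j(\alpha',\cdot,\cdot)\|_{L^{q'}_{\beta',y}}\,d\alpha'.
\]
Here $\alpha'$ ranges over an interval of length at most $C\ell_1$. On the part of the target where
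$\tilde w_j\neq0$, the variable $\beta$ ranges over an interval of length at most $C\ell_2$. The
support of $\tilde F_j$ has measure at most $C\ell_1M_2(M_1M_2)^{(n-1)/2}$, and
$1/q'-p/q=\delta$. By H\"older's inequality, the norm over the target satisfies
\[
\|\tilde w_j\|_{L^q}\le C\Big(\frac{\ell_1\ell_2}{M_1M_2}\Big)^{1/q}\|\tilde F_j\|_{L^{q'}}
\le C\Big(\frac{T'U'}{TU}\Big)^{1/q}
\Big(\frac{U'}U(M_1M_2)^{\frac{n+1}2}\Big)^\delta\|\tilde F_j\|_{L^{q/p}}.
\]
By bounded overlap and $\ell^{q/p}\subset\ell^q$, the same bound holds for $\tilde w_{M_1,M_2}$ in
terms of $\tilde F$. Since $\delta>0$, we can sum over $M_1\le8U$ and $M_2\le2/T'$. With
\eqref{Ftilde} this gives \eqref{block}.
\end{proof}

Fix a dyadic number $T_*\ge2$. For functions supported in $\{t-r\ge1\}$, define
\[
[w]_{T,U}=\Big(\frac TU\Big)^{1/q}\|w\|_{L^q(\Gamma_{T,U})},\qquad
\|w\|_*=\max_{T<T_*}\Big(\sum_{U\le T}U\,[w]_{T,U}^p\Big)^{1/p}.
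\]
Also put
\[
\Lambda=\begin{cases}T_*^{\gamma/(2p)},&p<p_1(n),\\(\log T_*)^{1/p},&p=p_1(n),\\1,&p>p_1(n).
\end{cases}
\]
By \eqref{mu}, $T^{1/p-\mu}\le C\Lambda$ for $1\le T\le T_*$. The constants below do not depend on
$T_*$.

\begin{lemma}\label{Lnl}
If $u$ is supported in $\{t-r\ge1\}$ and $|F|\le|u|^p$, then $\|E*F\|_*\le C\Lambda\|u\|_*^p$.
\end{lemma}

\begin{proof}
By the definition of $[u]_{T',U'}$ and H\"older's inequality,
\[
\|F\|_{L^{q/p}(\Gamma_{T',U'})}\le\Big(\frac{U'}{T'}\Big)^{p/q}[u]^p_{T',U'},\qquad
\|F\|_{L^1(\Gamma_{T',U'})}\le CU'\,T'^{\frac{n-1}2-\mu}[u]^p_{T',U'}.
\]
Put $\kappa=(1+\mu)/q\in(0,1)$. By \eqref{block}, the block $\Gamma_{T',U'}$ contributes at most
\[
C\,T'^{-\mu}(T'/U)^{\kappa}\,U'[u]^p_{T',U'}
\]
to $[E*F]_{T,U}$. If $U\ge8T'$, then \eqref{tail} gives the same bound with $\frac{n-1}2$ in place
of $\kappa$. Let $\Theta(z)=\min(z^\kappa,z^{(n-1)/2})$. Summing over $U'$, we get
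\begin{equation}\label{conv}
U^{1/p}[E*F]_{T,U}\le C\|u\|_*^p\sum_{T'\le T}T'^{\frac1p-\mu}
\Big(\frac{T'}U\Big)^{-1/p}\Theta\Big(\frac{T'}U\Big).
\end{equation}

If $p\le p_1(n)$, then $p\mu\le1$, so $p\kappa\le(p+1)/q<1$. Thus $\kappa<\frac1p<\frac{n-1}2$, and
$z^{-1/p}\Theta(z)$ is summable over $z\in2^{\mathbb Z}$. By Young's inequality, the $\ell^p$ norm
in $U$ of the sum in \eqref{conv} is at most
$C(\sum_{T'<T_*}T'^{1-p\mu})^{1/p}\le C\Lambda$.

If $p>p_1(n)$, then $p\mu>1$, so $\kappa<(1+\mu)/(p+1)<\mu$. Choose $\theta$ with
$\max(\kappa,1/p)<\theta<\mu$. Then $\Theta(z)\le z^\theta$ for all $z>0$. The sum in \eqref{conv}
is at most $U^{1/p-\theta}\sum_{T'}T'^{\theta-\mu}\le CU^{1/p-\theta}$, which belongs to $\ell^p$.
\end{proof}

\begin{lemma}\label{Lsource}
Let $1/p<\sigma<1$, and let $S$ be supported in $\{r\le R+1,\ t\ge R+2\}$. Then
$\|E*S\|_*\le C\|t^\sigma S\|_{L^2(\R^{1+n})}$.
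\end{lemma}

\begin{proof}
Normalize $\|t^\sigma S\|_{L^2}=1$. For integers $j\ge1$, let $S_j$ be the restriction of $S$ to
$j\le t<j+1$, and put $s_j=\|S_j\|_{L^2}$ and $w_j=E*S_j$. Use the energy and Sobolev inequalities
for $t\le j+2$, and \eqref{disp} for $t\ge j+2$. They give
$\|w_j(t)\|_{L^q}\le C\la t-j\ra^{-2/q}s_j$.

Let $\Sigma_k(t)=\{x:k\le t-r<k+1\}$. On this set $w_j=0$ if $k<j-R-2$. If $k\ge j+2R+4$, then
$\Sigma_k(t)$ has measure at most $C(t-j)^{n-1}$, and on it
\[
|w_j|\le C|c_n|\big((t-j)(k-j)\big)^{-\frac{n-1}2}s_j.
\]
Now $(n-1)(\frac12-\frac1q)=\frac2q$, $c_3=0$, and $\frac{n-1}2\ge\frac32$ for $n\ge4$. So for all
$j$ and $k$,
\[
\|w_j(t)\|_{L^q(\Sigma_k(t))}\le C\la t-j\ra^{-2/q}\la k-j\ra^{-3/2}s_j .
\]
On $\Gamma_{T,U}$ only $U\le k<2U$ and $j\le2U+R+2$ occur, and for such $j$ we have
$\int_T^{2T}\la t-j\ra^{-2}dt\le CU/T$. Therefore
\[
[E*S]_{T,U}\le C\Big\|\sum_j\la k-j\ra^{-3/2}s_j\Big\|_{\ell^q(U\le k<2U)}
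\le C\Big(\sum_{j\ge U/2}s_j^2\Big)^{1/2}+\frac CU\sum_{j<U/2}s_j\le CU^{-\sigma}.
\]
The last step uses the Cauchy--Schwarz inequality and $\sigma<1$. Since $p\sigma>1$, the lemma
follows.
\end{proof}

\section{The proof of Theorem \ref{T1}}

Let $u$ be an admissible solution, and let $T\ge2$ be smaller than its existence time. Fix a smooth
nonincreasing function $\eta$ with $\eta=1$ on $[0,\frac12]$ and $\eta=0$ on $[1,\infty)$. Put
\[
\eta_T(t)=\eta(t/T)^{2p'},\qquad I(T)=\int_{T/2}^T\!\int|u|^p\phi_0\,\eta_T\,dx\,dt,\qquad
s=n-\frac{(n-1)p}2=\frac{n-1}2-\mu .
\]
For a smooth solution of $\psi_{tt}=L\psi$ with $\psi|_{\partial\Omega}=0$, define
\[
G_\psi(T)=\eps\int(g\psi-f\psi_t)\big|_{t=0}\,dx+\int_0^T\!\!\int|u|^p\psi\,\eta_T\,dx\,dt .
\]
Testing \eqref{P} with $\eta_T\psi$ gives $G_\psi(T)=\iint u(\eta_T''\psi+2\eta_T'\psi_t)\,dx\,dt$.
The derivatives of $\eta_T$ are supported in $[T/2,T]$, and
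$T|\eta_T'|+T^2|\eta_T''|\le C\eta_T^{1/p}$. So H\"older's inequality yields
\begin{equation}\label{holder}
|G_\psi(T)|\le CI(T)^{1/p}\bigg(\int_{T/2}^T\!\int_{r\le t+R}
\Big(\frac{T^{-2}|\psi|+T^{-1}|\psi_t|}{\phi_0}\Big)^{p'}\phi_0\,dx\,dt\bigg)^{1/p'}.
\end{equation}

We first bound $I(T)$ from below.

\begin{lemma}\label{Llow}
There are $c,\eps_0>0$ such that $I(T)\ge c\,\eps^pT^s$ for $0<\eps\le\eps_0$ and all $T$ as above.
\end{lemma}

\begin{proof}
Suppose that $\psi=e^{-\lambda t}\phi$, with $\lambda\in(0,1]$ fixed and $|\phi|\le C\phi_\lambda$.
By \eqref{psi}, the last factor in \eqref{holder} is at most
$CT^{-1-\frac{n-1}2+\frac n{p'}}=CT^{-s/p}$. Hence
\begin{equation}\label{IG}
I(T)\ge c\,T^s|G_\psi(T)|^p.
\end{equation}
If $f,g\ge0$, then $G_{\psi_1}(T)\ge\eps\int(f+g)\phi_1\,dx\ge c\eps$, which proves the lemma. This
case does not use admissibility, and neither does the rest of the section after this lemma.

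In general, take $\lambda$ and $\phi$ from Lemma \ref{Lpair}, and let $\psi=e^{-\lambda t}\phi$. If
$G_\psi(T)\ge\eps/2$, we are done by \eqref{IG}. Otherwise, since $|\psi|\le C\psi_\lambda$,
\begin{equation}\label{alt}
\iint|u|^p\psi_\lambda\eta_T\,dx\,dt\ge2c_1\eps,
\end{equation}
with $c_1>0$ independent of $\eps$ and $T$.

Let $0<\lambda'\le\lambda/2$, to be fixed below. We claim that the times $t\le1/\lambda'$
contribute at most $c_1\eps$ to \eqref{alt} when $\eps$ is small, depending on $\lambda'$. The
function $y(t)=\|u(t)\|_{L^{p+1}}$ is continuous, since $p+1<\frac{2n}{n-2}$, and $y(0)\le C\eps$.
For $t\le1/\lambda'$ the support of $u(t)$ is bounded. So Sobolev's inequality and admissibility
give
\[
y^2\le C_{\lambda'}\|\nabla u\|_{L^2}^2\le C_{\lambda'}(\eps^2+y^{p+1}).
\]
By continuity, $y\le C_{\lambda'}\eps$ for small $\eps$. The contribution in question is thus at
most $C_{\lambda'}\eps^p$, which proves the claim.

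For $t\ge1/\lambda'$ and $r\le t+R$, \eqref{psi} gives
$\psi_{\lambda'}\ge c(\lambda/\lambda')^{(n-1)/2}\psi_\lambda$. Also
$|\int(g+\lambda'f)\phi_{\lambda'}\,dx|\le C$. These two constants are independent of $\lambda'$.
Hence
\[
G_{\psi_{\lambda'}}(T)\ge\big(c\,c_1(\lambda/\lambda')^{\frac{n-1}2}-C\big)\eps .
\]
Fix $\lambda'$ so small that the right side is at least $\eps$, and then fix $\eps_0$. Now apply
\eqref{IG} to $\psi_{\lambda'}$.
\end{proof}

\noindent\emph{The case $p<p_1(n)$.}
Take $\psi=\phi_0$ in \eqref{holder}. Since $I(T)\le G_{\phi_0}(T)+C\eps$, Young's inequality gives
\[
I(T)\le C\eps+CT^{n+1-2p'}.
\]
By Lemma \ref{Llow}, either $\eps^{p-1}T^s\le C$ or $\eps^pT^{s-n-1+2p'}\le C$. We have
\[
s\ge\frac1p-\mu=\frac\gamma{2p},\qquad s-n-1+2p'=\frac\gamma{2(p-1)} .
\]
In both cases $T\le C\eps^{-2p(p-1)/\gamma}$.

\medskip
\noindent\emph{The case $p=p_1(n)$.}
Here $s=\frac{n-1}2-\frac1p>0$, and we argue as in \cite{ISW,SW}. Let
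$\Psi=\int_0^1\psi_\lambda\lambda^{s-1}d\lambda$. For $t\ge1$ and $r\le t+R$, \eqref{psi} gives
\[
\Psi\approx\phi_0\,t^{-s},\qquad
|\Psi_t|\le C\phi_0\,t^{-\frac{n-1}2}\int_0^1e^{-\lambda|t-r|/2}\lambda^{-1/p}d\lambda
\le C\phi_0\,t^{-\frac{n-1}2}\la t-r\ra^{-1/p'} .
\]
The last bound also holds for $t^{-1}\Psi$. So for $\psi=\Psi$, the last factor in \eqref{holder}
is at most $CT^{-s/p}(\log T)^{1/p'}$. Put $J(T)=T^{-s}I(T)$. By Lemma \ref{Llow},
$J(T)\ge c\eps^p$, and therefore
\begin{equation}\label{crit}
\iint|u|^p\Psi\eta_T\,dx\,dt\le C\eps+CJ(T)^{1/p}(\log T)^{1/p'}\le CJ(T)^{1/p}(\log T)^{1/p'}.
\end{equation}
On the other hand, $J(\rho)\le C\int_{\rho/2}^\rho\int|u|^p\Psi\eta_T\,dx\,dt$ for
$2\le\rho\le T$, because $\eta_\rho\le\eta_T$. By Fubini's theorem,
$\int_2^TJ(\rho)\,d\rho/\rho$ is at most a constant times the left side of \eqref{crit}. Thus
$Y(z)=\int_2^{e^z}J(\rho)\,d\rho/\rho$ satisfies
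\[
Y'(z)\ge c\eps^p,\qquad Y(z)^p\le Cz^{p-1}Y'(z).
\]
Suppose that $z\ge2$ and that the solution exists beyond time $e^{2z}$. The first inequality gives
$Y(z)\ge c\eps^pz$. Integrating the second over $[z,2z]$, we get
\[
c\,z^{2-p}\le Y(z)^{1-p}\le C(\eps^pz)^{1-p}.
\]
Hence $z\le C\eps^{-p(p-1)}$. This proves Theorem \ref{T1}.\qed

\section{The proof of Theorem \ref{T2}}

Translate time so that the data are given at $t=t_0$, where $t_0\ge8(R+1)$ is a large integer
chosen below. Let $T_*>2t_0$ be dyadic, and let $k\ge1$. With $\eta$ as in Section 3, put
\[
\vartheta(t)=\eta(t/T_*),\qquad F(u)=\min(|u|^p,k|u|),\qquad G(u)=\int_0^uF(z)\,dz .
\]
Since $F$ is globally Lipschitz, the Dirichlet problem
\begin{equation}\label{approx}
u_{tt}-Lu=\vartheta(t)F(u),\qquad(u,u_t)(t_0)=(\eps f,\eps g)
\end{equation}
has a unique solution in $C([t_0,\infty);H_0^1)\cap C^1([t_0,\infty);L^2)$. It depends continuously
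on $\eps\in[0,1]$, and it is supported in $\{t-r\ge t_0-R\}$. We set $u=0$ for $t<t_0$.

We shall bound $\|u\|_*$ uniformly in $k$. Until $t_0$ is fixed, $C$ is independent of
$k,T_*,\eps$ and $t_0$, while $C_0$ may also depend on $t_0$. The multiplier computations below are
written for smooth functions. The resulting inequalities extend to $u$ by approximation in the
linear equation, whose right side lies in $L^1_{\rm loc}L^2$.

Fix $\sigma$ with
\begin{equation}\label{sigma}
\frac2p<2\sigma<\min\Big(\frac2p+\delta,\ 1+\frac1p\Big).
\end{equation}
In particular $1/p<\sigma<1$. Define
\[
e(t)=\int_{r\le R+1}(|\partial u|^2+u^2)\,dx,\qquad
W(t)=\int_{r\le t/2}\big(|\partial u|^2+\la r\ra^{-2}u^2\big)dx,
\]
and
\[
\mathcal B=\int_{t_0}^{T_*}t^{2\sigma}e\,dt,\quad
\mathcal W=T_*^{2\sigma}W(T_*)+\int_{t_0}^{T_*}t^{2\sigma-1}W\,dt,\quad
\mathcal N=\int_{t_0}^{T_*}\!\!\int t^{2\sigma}\frac{|u|^{p+1}}{\la r\ra}\,dx\,dt .
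\]

\begin{lemma}\label{LN}
$\mathcal N\le C\Lambda\|u\|_*^{p+1}$.
\end{lemma}

\begin{proof}
On each block we use H\"older's inequality with exponents $q/(p+1)$ and $1/\delta$.

If $U\le T/8$, then $r\ge T/2$ on $\Gamma_{T,U}$. The block contributes at most
\[
CT^{2\sigma-1}(T^nU)^\delta(U/T)^{1-\delta}[u]_{T,U}^{p+1}
=CT^{2\sigma-1-\mu}\,U[u]_{T,U}^{p+1},
\]
and $\sum_UU[u]^{p+1}_{T,U}\le\|u\|_*^{p+1}$.

If $U\ge T/4$, then $\|u\|_{L^q(\Gamma_{T,U})}\le CT^{-1/p}\|u\|_*$. Also
$\|\la r\ra^{-1}\|_{L^{1/\delta}(\Gamma_{T,U})}\le(\iint_{\Gamma_{T,U}}\la r\ra^{-1})^\delta
\le CT^{n\delta}$, and $n\delta=1-\mu-\delta$. The block contributes at most
$CT^{2\sigma-\mu-\delta-1/p}\|u\|_*^{p+1}$.

By \eqref{sigma}, both exponents of $T$ are strictly less than $1/p-\mu$. Summing over $T<T_*$
proves the lemma.
\end{proof}

The next lemma comes from the conformal multiplier. It needs no geometric assumption.

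\begin{lemma}\label{LW}
If $t_0$ is large enough, then $\mathcal W\le C_0\eps^2+Ct_0^{-1}\mathcal B+C\mathcal N$.
\end{lemma}

\begin{proof}
Define
\begin{align*}
2\mathfrak e&=u_t^2+A\nabla u\cdot\nabla u,\\
2\mathfrak q&=\big(tu_t+x\cdot\nabla u+(n-1)u\big)^2+|t\nabla u+xu_t|^2+|x\wedge\nabla u|^2,
\end{align*}
and put $\mathfrak d=\chi\mathfrak q+(1-\chi)t^2\mathfrak e$ and $Q(t)=\int\mathfrak d\,dx$. We
first show that
\begin{equation}\label{coer}
t^2W(t)\le CQ(t).
\end{equation}
For $r\le t/2$ we have $t^2|\partial u|^2\le C(\mathfrak d+u^2)$. Let
$\Phi=(1-r^2/t^2)^{(n-1)/2}u$. Then
\[
t^2\partial_r\Phi=\Big(1-\frac{r^2}{t^2}\Big)^{\frac{n-3}2}
\Big(t(tu_r+ru_t)-r\big(tu_t+ru_r+(n-1)u\big)\Big).
\]
Since $n\ge3$, this gives $t^2|\partial_r\Phi|^2\le C\mathfrak d$ for $r\ge R+1$. For $r\le R+1$ we
have $t^2|\partial_r\Phi|^2\le C(\mathfrak d+u^2)$. By Hardy's inequality,
\[
t^2\int_{r\le t/2}\frac{u^2}{r^2}\,dx\le Ct^2\int|\partial_r\Phi|^2dx
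\le CQ+C\int_{r\le R+1}u^2dx .
\]
For large $t_0$ the last term is absorbed on the left. Then also $\int_{r\le t/2}u^2dx\le CQ$, and
\eqref{coer} follows.

Let $Zu=(t^2+r^2)u_t+2t\,x\cdot\nabla u+(n-1)tu$. Direct computation gives
\begin{align*}
(\Box u)\,Zu&=\partial_t\mathfrak q
-\dv\big((Zu)\nabla u+tx(u_t^2-|\nabla u|^2)+(n-1)x\,uu_t\big),\\
(u_{tt}-Lu)\,t^2u_t&=\partial_t(t^2\mathfrak e)-\dv(t^2u_tA\nabla u)-2t\mathfrak e .
\end{align*}
Multiply the first identity by $\chi$ and the second by $1-\chi$, add, and integrate. We have $A=I$
on the support of $\chi$, and $u_t=0$ on $\partial\Omega$. The two terms
$t^2u_t\nabla u\cdot\nabla\chi$ cancel. Therefore
\[
Q'=\int\vartheta F(u)\big((t^2+\chi r^2)u_t+2t\chi\,x\cdot\nabla u+(n-1)t\chi u\big)dx+O(te).
\]
Put $P(t)=\int|u|^{p+1}dx$ and $\tilde Q=Q-\vartheta\int(t^2+\chi r^2)G(u)\,dx$. Write
$F(u)\partial u=\partial G(u)$ and integrate by parts in $x$. Since $r\le t$ on the support of $u$,
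$|\vartheta'|\le C/t$, and $|G(u)|,|uF(u)|\le|u|^{p+1}$, we obtain
\[
\tilde Q'\le Ct(e+P),\qquad|\tilde Q-Q|\le2t^2P .
\]
It follows that
\[
(t^{2\sigma-2}\tilde Q)'+(2-2\sigma)t^{2\sigma-3}Q\le Ct^{2\sigma-1}(e+P).
\]
Integrate over $[t_0,T_*]$. We have $\tilde Q(t_0)\le C_0\eps^2$, and $\tilde Q(T_*)=Q(T_*)$ because
$\vartheta(T_*)=0$. Also $\int t^{2\sigma-1}P\,dt\le C\mathcal N$. The lemma now follows from
\eqref{coer}.
\end{proof}

\begin{lemma}\label{LB}
Assume {\rm(A)} or {\rm(B)}. There is $c_1>0$ such that if $\Lambda\|u\|_*^{p-1}\le c_1$, then
\[
\mathcal B\le C_0\eps^2+C\mathcal W+C\mathcal N.
\]
\end{lemma}

\begin{proof}
Let $\zeta=\zeta_0(x/t)$, where $\zeta_0$ is smooth, equals $1$ on $B_{1/4}$ and is supported in
$B_{1/2}$. Put $\rho=2(R+1)$. Then $\zeta=1$ for $r\le\rho$ and $t\ge t_0$.

\smallskip
\emph{Case {\rm(A)}.} Choose $\theta\in(0,\frac12)$ with $(x\cdot\nabla)A\le(2-4\theta)A$. Let
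\[
X=\min\Big(1,\frac\rho r\Big)x,\qquad
\omega=\min\Big(\frac n2-\theta,\frac{(n-1)\rho}{2r}\Big),\qquad Mv=X\cdot\nabla v+\omega v .
\]
The function $\omega$ is constant for $r\le\rho_1=\frac{(n-1)\rho}{n-2\theta}$, and
$R+1<\rho_1<\rho$. If $v$ has bounded spatial support and vanishes on $\partial\Omega$, integration
by parts gives
\begin{align*}
\int(v_{tt}-Lv)Mv\,dx={}&\frac d{dt}\int v_tMv\,dx+\int\mathfrak b\,dx
+\int v\,\nabla\omega\cdot\nabla v\,dx\\
&+\frac12\int_{\partial\Omega}(x\cdot\mathbf n)(A\mathbf n\cdot\mathbf n)
|\partial_{\mathbf n}v|^2dS,
\end{align*}
where
\[
\mathfrak b=\Big(\frac{\dv X}2-\omega\Big)(v_t^2-A\nabla v\cdot\nabla v)
+a_{ij}\,\partial_jv\,\partial_iX^l\,\partial_lv-\frac12\big((X\cdot\nabla)A\big)\nabla v\cdot\nabla v .
\]
The boundary term is nonnegative. For $r<\rho$ we have
$\mathfrak b\ge\theta(v_t^2+A\nabla v\cdot\nabla v)$. For $r>\rho$ we have
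$\mathfrak b=\frac\rho r(|\nabla v|^2-v_r^2)\ge0$. Since $n\ge3$, $-\Delta\omega$ is a nonnegative
measure, and it has a positive part on the sphere $r=\rho_1$. So
$\int v\nabla\omega\cdot\nabla v\,dx\ge c\int_{r=\rho_1}v^2dS$. By Poincar\'e's inequality,
\begin{equation}\label{mor}
\frac d{dt}\int v_tMv\,dx+c\int_{r\le R+1}(|\partial v|^2+v^2)\,dx\le\int(v_{tt}-Lv)Mv\,dx .
\end{equation}

Take $v=t^\sigma\zeta u$. Then $v_{tt}-Lv=t^\sigma\zeta\vartheta F(u)+H$, where $H$ is supported in
$r\le t/2$ and
\[
t|H|+|v_t|+|Mv|\le Ct^\sigma\big(|\partial u|+\la r\ra^{-1}|u|\big).
\]
Hence $|\int v_tMv\,dx|\le Ct^{2\sigma}W$ and $\int|H\,Mv|\,dx\le Ct^{2\sigma-1}W$. The nonlinear
term is
\[
t^{2\sigma}\vartheta\int\Big(\zeta^2X\cdot\nabla G(u)
+(\zeta X\cdot\nabla\zeta+\omega\zeta^2)\,uF(u)\Big)dx
\le Ct^{2\sigma}\int\frac{|u|^{p+1}}{\la r\ra}\,dx,
\]
by integration by parts and $|\dv(\zeta^2X)|\le C\la r\ra^{-1}$. Integrating \eqref{mor} over
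$[t_0,T_*]$ proves the lemma in this case.

\smallskip
\emph{Case {\rm(B)}.} Let $T$ be dyadic with $t_0/2<T<T_*$. We apply \eqref{S} on
$I_T=[\max(t_0,T/2),2T]$ to $v=(1-\eta(t/T))\zeta u$. Its data vanish if $T>2t_0$, and have energy
at most $C\eps^2$ otherwise. The function $v$ is supported in $r\le t/2$, and there
\[
|v_{tt}-Lv|\le|u|^{p-1}|v|+CT^{-1}\big(|\partial u|+T^{-1}|u|\big).
\]
On $I_T\times\{r\le t/2\}$ we have $\|u\|_{L^q}\le CT^{-1/p}\|u\|_*$. For $n=3,4$ and
$p\le p_1(n)$ one checks that $(p-1)\frac{n+2}2\le q$. So H\"older's inequality on this set gives
\[
\big\||u|^{p-1}\big\|_{L_t^{\frac{n+2}4}L_x^{\frac{n+2}2}}\le CT^{1-\mu}\|u\|_{L^q}^{p-1}
\le CT^{\frac1p-\mu}\|u\|_*^{p-1}\le C\Lambda\|u\|_*^{p-1}.
\]
If $c_1$ is small, the $L^1_tL^2_x$ norm of $|u|^{p-1}|v|$ is therefore absorbed by the first term
in \eqref{S}. We obtain
\[
\int_{\max(t_0,T)}^{2T}e\,dt\le C\eps^2\mathbf 1_{\{T\le2t_0\}}+\frac CT\int_{I_T}W\,dt .
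\]
Multiply by $T^{2\sigma}$ and sum over $T$.
\end{proof}

\noindent\emph{The a priori bound.}
Assume $\Lambda\|u\|_*^{p-1}\le c_1$. Fix $t_0$ so large that the term $Ct_0^{-1}\mathcal B$ can be
absorbed when Lemmas \ref{LW} and \ref{LB} are combined. With Lemma \ref{LN} we get
\begin{equation}\label{Bbound}
\mathcal B\le C\eps^2+C\Lambda\|u\|_*^{p+1}.
\end{equation}
The function $\chi u$ has zero data at $t_0$, and $A=I$ on its support. So for $t<T_*$,
\[
u=(1-\chi)u+E*(\chi\vartheta F(u))+E*S,\qquad S=-\mathbf 1_{\{t<T_*\}}[\Delta,\chi]u .
\]
Here $\|t^\sigma S\|_{L^2}\le C\mathcal B^{1/2}$. The function $(1-\chi)u$ meets only blocks with
$U\approx T$. The Sobolev embedding $H^1\subset L^q$ in $1+n$ dimensions, applied on unit time
intervals, gives $\|(1-\chi)u\|_{L^q(T\le t<2T)}\le CT^{-\sigma}\mathcal B^{1/2}$. Hence
$\|(1-\chi)u\|_*\le C\mathcal B^{1/2}$. By Lemmas \ref{Lnl} and \ref{Lsource} and by
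\eqref{Bbound},
\[
\|u\|_*\le C\eps+C\big(\Lambda\|u\|_*^{p-1}\big)^{1/2}\|u\|_*+C\Lambda\|u\|_*^p .
\]
So there are $c_2,C_2>0$, independent of $k$ and $T_*$, such that $\Lambda\|u\|_*^{p-1}\le c_2$
implies $\|u\|_*\le C_2\eps$. For fixed $k$ and $T_*$, the norm $\|u\|_*$ is continuous in $\eps$
and vanishes at $\eps=0$. Therefore
\begin{equation}\label{final}
\|u\|_*\le C_2\eps\qquad\text{whenever}\qquad\Lambda\,(C_2\eps)^{p-1}<c_2 .
\end{equation}
For small $\eps$, the condition in \eqref{final} allows $T_*\ge c\eps^{-2p(p-1)/\gamma}$ if
$p<p_1(n)$, and $T_*\ge\exp(c\eps^{-p(p-1)})$ if $p=p_1(n)$. If $p>p_1(n)$, it allows every $T_*$.

\medskip
\noindent\emph{Passage to the limit.}
Let $u_k$ solve \eqref{approx}. If $p\le p_1(n)$, keep $T_*$ fixed as just described, and let
$I=[t_0,T_*/2]$. If $p>p_1(n)$, take $T_*=2^k$, and let $I=[t_0,t_1]$ for an arbitrary $t_1>t_0$.
For large $k$ we have $\vartheta=1$ on $I$, so the energy
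$\mathcal E_k(t)-\int G(u_k)\,dx$ is conserved on $I$, where
$\mathcal E_k=\frac12\int((\partial_tu_k)^2+A\nabla u_k\cdot\nabla u_k)\,dx$. Thus
\begin{equation}\label{energy}
\mathcal E_k(t)\le C+\int|u_k(t)|^{p+1}dx,\qquad t\in I .
\end{equation}
By \eqref{final}, $u_k$ is bounded in $L^q(I\times\R^n)$, and hence in $L^{p+1}(I\times\R^n)$.
Integrating \eqref{energy}, we see that $u_k$ is bounded in $H^1(I\times\R^n)$. By the trace
theorem, $u_k(t)$ is bounded in $L^{2n/(n-1)}$, uniformly for $t\in I$. H\"older's and Sobolev's
inequalities then give
\[
\int|u_k(t)|^{p+1}dx\le C_I\big(1+\mathcal E_k(t)^{\max(\mu,0)}\big).
\]
Since $\mu<1$, \eqref{energy} shows that $\mathcal E_k$ is bounded on $I$, uniformly in $k$.

By the Rellich and Arzel\`a--Ascoli theorems, a subsequence converges to a limit $u$ strongly in
$C(I;L^{p+1})$, and weakly-$*$ in $L^\infty(I;H^1_0)$ with $\partial_tu_k\rightharpoonup u_t$
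weakly-$*$ in $L^\infty(I;L^2)$. When $p>p_1(n)$, we take a diagonal subsequence as
$t_1\to\infty$. The nonlinear terms converge to $|u|^p$ in $L^1$, and the potential energies
converge to $\int|u|^pu/(p+1)\,dx$. So $u$ is a weak solution, and it is admissible by lower
semicontinuity. Translating time back proves Theorem \ref{T2}.\qed

\begin{thebibliography}{99}\small
\bibitem{BSS} M. D. Blair, H. F. Smith, C. D. Sogge, Strichartz estimates for the wave equation on
manifolds with boundary, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).
\bibitem{Burq} N. Burq, Global Strichartz estimates for nontrapping geometries: about an article by
H. Smith and C. Sogge, Comm. Partial Differential Equations 28 (2003).
\bibitem{DMSZ} Y. Du, J. Metcalfe, C. D. Sogge, Y. Zhou, Concerning the Strauss conjecture and
almost global existence for nonlinear Dirichlet-wave equations in 4-dimensions, Comm. Partial
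Differential Equations 33 (2008).
\bibitem{GLS} V. Georgiev, H. Lindblad, C. D. Sogge, Weighted Strichartz estimates and global
existence for semilinear wave equations, Amer. J. Math. 119 (1997).
\bibitem{HMSSZ} K. Hidano, J. Metcalfe, H. F. Smith, C. D. Sogge, Y. Zhou, On abstract Strichartz
estimates and the Strauss conjecture for nontrapping obstacles, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{ISW} M. Ikeda, M. Sobajima, K. Wakasa, Blow-up phenomena of semilinear wave equations and
their weakly coupled systems, J. Differential Equations 267 (2019).
\bibitem{John} F. John, Blow-up of solutions of nonlinear wave equations in three space dimensions,
Manuscripta Math. 28 (1979).
\bibitem{LLWW} N.-A. Lai, M. Liu, K. Wakasa, C. Wang, Lifespan estimates for 2-dimensional
semilinear wave equations in asymptotically Euclidean exterior domains, arXiv:2006.12192.
\bibitem{LZ14} N.-A. Lai, Y. Zhou, An elementary proof of Strauss conjecture, J. Funct. Anal. 267
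(2014).
\bibitem{LZ15} N.-A. Lai, Y. Zhou, Finite time blow up to critical semilinear wave equation outside
the ball in 3-D, Nonlinear Anal. 125 (2015).
\bibitem{LZ16} N.-A. Lai, Y. Zhou, Nonexistence of global solutions to critical semilinear wave
equations in exterior domain in high dimensions, Nonlinear Anal. 143 (2016).
\bibitem{LS} H. Lindblad, C. D. Sogge, Long-time existence for small amplitude semilinear wave
equations, Amer. J. Math. 118 (1996).
\bibitem{Met} J. Metcalfe, Global Strichartz estimates for solutions to the wave equation exterior
to a convex obstacle, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{Mor} C. S. Morawetz, The limiting amplitude principle, Comm. Pure Appl. Math. 15 (1962);
Time decay for the nonlinear Klein--Gordon equation, Proc. Roy. Soc. A 306 (1968).
\bibitem{Sid} T. C. Sideris, Nonexistence of global solutions to semilinear wave equations in high
dimensions, J. Differential Equations 52 (1984).
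\bibitem{SS} H. F. Smith, C. D. Sogge, Global Strichartz estimates for nontrapping perturbations of
the Laplacian, Comm. Partial Differential Equations 25 (2000).
\bibitem{SW} M. Sobajima, K. Wakasa, Finite time blowup of solutions to semilinear wave equation in
an exterior domain, arXiv:1812.09182.
\bibitem{StW} E. M. Stein, G. Weiss, Introduction to Fourier Analysis on Euclidean Spaces,
Princeton University Press, 1971.
\bibitem{Str} R. S. Strichartz, Convolutions with kernels having singularities on a sphere, Trans.
Amer. Math. Soc. 148 (1970).
\bibitem{TW} H. Takamura, K. Wakasa, The sharp upper bound of the lifespan of solutions to critical
semilinear wave equations in high dimensions, J. Differential Equations 251 (2011).
\bibitem{Tat} D. Tataru, Strichartz estimates in the hyperbolic space and global existence for the
semilinear wave equation, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{WY} K. Wakasa, B. Yordanov, Blow-up of solutions to critical semilinear wave equations
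with variable coefficients, arXiv:1807.02772.
\bibitem{Wang} C. Wang, Long time existence for semilinear wave equations on asymptotically flat
space-times, arXiv:1504.05652.
\bibitem{YZ} B. Yordanov, Q. S. Zhang, Finite time blow up for critical wave equations in high
dimensions, J. Funct. Anal. 231 (2006).
\bibitem{Yu} X. Yu, Generalized Strichartz estimates on perturbed wave equation and applications on
Strauss conjecture, arXiv:0905.0038.
\bibitem{ZZ} D. Zha, Y. Zhou, Lifespan of classical solutions to quasilinear wave equations outside
of a star-shaped obstacle in four space dimensions, J. Math. Pures Appl. 103 (2015).
\bibitem{Zhou} Y. Zhou, Blow up of solutions to semilinear wave equations with critical exponent in
high dimensions, Chinese Ann. Math. Ser. B 28 (2007).
\bibitem{ZH} Y. Zhou, W. Han, Blow-up of solutions to semilinear wave equations with variable
coefficients and boundary, J. Math. Anal. Appl. 374 (2011).
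\end{thebibliography}

\end{document}
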